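\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Vt}{\widetilde{\mathcal{V}}}
\newcommand{\Mt}{\widetilde{\mathfrak{M}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The II$_1$ factors of graph manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to isomorphism and up to amplification, the group factors of graph manifolds that have no Seifert piece of three small types. The complete invariant is a finite weighted graph. It is computed from the JSJ graph, the orientability of the bases and the intersection numbers of adjacent fibres. The proof writes a matrix amplification of the factor as a free product with amalgamation over an abelian algebra, and then recovers this description from the factor. The weighted graph is still an invariant when small pieces are present. It follows that all these factors have trivial fundamental group and remember the number of JSJ tori. On the other hand, they detect neither non-positive curvature nor the presence of a boundary.
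\end{abstract}
\maketitle

\section{Introduction.}

This paper concerns the question of when two graph manifolds have isomorphic group von Neumann algebras. We answer it in terms of a finite combinatorial invariant.

By a \emph{graph manifold} we mean a compact connected orientable irreducible $3$-manifold $N$, with empty or incompressible toral boundary, whose JSJ decomposition has at least one torus and whose pieces are all Seifert fibred over hyperbolic $2$-orbifolds. A piece is \emph{small} if its base is a disc with two or three cone points, or an annulus with one cone point. In particular, a piece without exceptional fibres is never small. Every graph manifold has a finite cover with no small pieces (see \cite{BS}).

For a piece $v$, put $\kappa_v=1$ if its base is orientable and $\kappa_v=2$ otherwise. If a JSJ torus joins $v$ to $w$ and the two fibres have intersection number $p\geq1$ in it, we call $m=p\kappa_v\kappa_w$ its \emph{multiplicity}. Let $K(v,w)$ be the multiset to which every torus leading from $v$ to $w$ contributes $m$ copies of the number $1/m$. A torus with $v$ on both sides is counted once in each direction. Thus $K(v,w)=K(w,v)$.

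Call $v$ and $v'$ \emph{twins} if there is a number $\lambda(v',v)>0$ such that $K(v',w)=\lambda(v',v)K(v,w)$ for all $w$. Here a scalar multiplies each member of a multiset. Denoting the class of twins of $v$ by $[v]$, we set
\[
\lambda_v=\sum_{v'\in[v]}\lambda(v',v),\qquad \widehat K([v],[w])=\lambda_v\lambda_w\,K(v,w).
\]
This does not depend on the representatives. We regard $\widehat K=\widehat K_N$ as a graph on the set of classes, with weighted multiple edges. We prove:

\begin{thm}\label{main}
Let $N,N'$ be graph manifolds and let $t>0$. Consider the conditions

\textup{(a)} $L(\pi_1N')\cong L(\pi_1N)^t$;

\textup{(b)} $\widehat K_N=t\,\widehat K_{N'}$, up to a bijection between the classes of twins.

\noindent Then \textup{(a)} implies \textup{(b)}. If $N$ and $N'$ have no small pieces, then \textup{(a)} and \textup{(b)} are equivalent.
\end{thm}

The sum of all the weights of $\widehat K_N$ is twice the number of JSJ tori. This gives:

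\begin{cor}
For every graph manifold $N$, the factor $L(\pi_1N)$ has trivial fundamental group, and it determines the number of JSJ tori of $N$.
\end{cor}

In the absence of small pieces, the theorem says that the factor forgets the genera of the bases, the exceptional fibres, the Euler numbers and the boundary of $N$. For comparison, all closed graph manifold groups are quasi-isometric \cite{BN}, while their factors fall into infinitely many stable isomorphism classes. We do not know whether (b) implies (a) when small pieces are allowed. Their absence is used only in Lemma \ref{cocycles}(b).

The main step towards (b)$\Rightarrow$(a) is to show that a matrix algebra over $L(\pi_1N)$ has the form
\[
\big(L^\infty(X)\mathbin{\bar\otimes}L(\F_\infty)\big)*_{L^\infty(X)}\big(L^\infty(E)\rtimes\mathbb Z/2\big).
\]
Here $X$ and $E$ are the vertices and the oriented edges of a measured graph, which is a continuous version of $\widehat K_N$. The technique of exhibiting a factor as a corner of a free product over an abelian algebra, governed by a weighted graph, appears in \cite{GJS} for planar algebras. The passage from HNN extensions to amalgams by amplification is in \cite{Ued}.

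The isomorphisms rest on the method by which OpenAI proved that the free group factors are isomorphic \cite{OAI}. Shlyakhtenko found free complements for boundary curves and other words \cite{Sh1,Sh2}. Grabowski and Wirth \cite{GW} integrated square-summable cocycles, and proved free absorption and free complementation with prescribed abelian subalgebras moved only by unitary conjugation. Section 3 uses their integration theorem and follows their scheme, which we carry out for orbifold groups.

The implication (a)$\Rightarrow$(b) belongs to the Bass--Serre rigidity theory of \cite{IPP,CH}. The closest results known to us are the rigidity theorems for graph products \cite{CDD,HI}, which apply to right-angled Artin groups, and the partial classification of Baumslag--Solitar factors \cite{MV}. We know of no earlier classification of the factors of closed graph manifolds.

The paper ends with examples. One is a pair of closed graph manifolds with isomorphic factors, exactly one of which has a CAT(0) fundamental group.

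\section{An amplification associated to a graph manifold.}

Let $\Gamma=\pi_1N$ act on the Bass--Serre tree of the JSJ decomposition. For a vertex $x$, let $G_x$ be its stabilizer and $H_x\lhd G_x$ the infinite cyclic fibre subgroup. An oriented edge $\ep$ has a source $s(\ep)$, a range $r(\ep)$, an opposite $\bar\ep$ and a stabilizer $G_\ep\cong\mathbb Z^2$. We use two standard facts. First, $H_{s(\ep)}\times H_{r(\ep)}$ is a subgroup of $G_\ep$, whose index is the intersection number. Second, the boundary subgroups of a compact hyperbolic orbifold form a malnormal family, so that $G_\ep\cap G_{\ep'}=H_x$ for distinct edges $\ep,\ep'$ with source $x$.

\begin{lem}\label{tree}
\textup{(a)} $H_x\cap H_y=1$ if $x\ne y$, and $H_x\cap G_y=1$ if $d(x,y)\geq2$.

\textup{(b)} $H_{r(\ep)}\cap G_{\ep'}=1$ if $\ep'\neq\ep$ and $s(\ep')=s(\ep)$.

\textup{(c)} If $\ep'\notin\{\ep,\bar\ep\}$, then $G_\ep\cap G_{\ep'}$ lies in $H_{s(\ep)}$ or in $H_{r(\ep)}$.

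\textup{(d)} $\Gamma$ is icc.
\end{lem}

\begin{proof}
An element that fixes a segment of length two lies in the fibre subgroup of its midpoint, and adjacent fibre subgroups meet trivially. This gives (a), (b) and (c). An element $g$ with finite conjugacy class centralizes a finite index subgroup of each $H_x$. By (a), $gx=x$ for every $x$, and by (a) again $g=1$.
\end{proof}

Let $n$ be twice the number of JSJ tori. Choose representatives for the $n$ orbits of oriented edges, in such a way that two representatives whose sources are in one orbit have the same source. Let
\[
\M=M_n(L\Gamma),
\]
with rows and columns indexed by the representatives, and with the trace $\Tr$ for which $\Tr(1)=n$. The elements $[\ep,g,\ep']=e_{\ep\ep'}\otimes g$ form an orthonormal basis of $L^2(\M)$. We think of $[\ep,g,\ep']$ as a move from the edge $\ep$ to the edge $g\ep'$.

Let $\V$ be the subalgebra spanned by the moves with $s(g\ep')=s(\ep)$, and $B$ the subalgebra spanned by those with $g\ep'=\ep$. Then
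\[
B=\bigoplus_\ep L(G_\ep)\ \subset\ \V=\bigoplus_v\V_v .
\]
Here $\V_v=M_d(LG_x)$, where $x$ is the chosen vertex over the piece $v$ and $d$ is the number of representatives with source $x$. We write $B_v=B\cap\V_v$, and $Z$ for the centre of $\V$.

For each representative $\ep$, write $\bar\ep=g_\ep\ep^*$ with $\ep^*$ a representative. Since $\ep^*\ne\ep$, we may arrange that $g_{\ep^*}=g_\ep^{-1}$. Then $J=\sum_\ep[\ep,g_\ep,\ep^*]$ is a self-adjoint unitary that normalizes $B$. Put $\W=B+BJ\cong B\rtimes\mathbb Z/2$.

\begin{lem}\label{amalgam}
$\M=\V*_B\W$. The closed span of $\V J\V$ is the closed span of the moves with $d(s(\ep),s(g\ep'))=1$.
\end{lem}

\begin{proof}
A move in $\V\ominus B$ turns an edge about its source, and a move in $BJ$ reverses it. Any move is a product of turns and reversals. In an alternating product of nontrivial turns and reversals, the source follows a path without backtracking. Such a product therefore does not return to the initial edge, and is orthogonal to $B$. The last assertion describes the products with exactly one reversal.
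\end{proof}

Let $O_v$ be the base of $v$ if that is orientable, and its orientation cover otherwise. Let $P_v$ be the orbifold fundamental group of $O_v$. It has a presentation
\begin{equation}\label{pres}
\begin{gathered}
P_v=\big\langle y_1,y_1',\dots,y_g,y_g',\ x_1,\dots,x_k,\ c_1,\dots,c_{b-1}\ \big|\ x_j^{\alpha_j}=1\big\rangle,\\
c_b^{-1}=W:=[y_1,y_1']\cdots[y_g,y_g']\,x_1\cdots x_k\,c_1\cdots c_{b-1},
\end{gathered}
\end{equation}
in which $c_1,\dots,c_b$ represent the boundary components. This is a non-amenable, icc, virtually free group. Let $X_v$ be the dual group $\widehat H_x=\mathbb T$ if $\kappa_v=1$, and its quotient by inversion if $\kappa_v=2$. We give $X_v$ the image of Haar measure.

\begin{lem}\label{vertex}
The centre of $\V_v$ is $L^\infty(X_v)\subset B_v$, and
\[
(B_v\subset\V_v)\ \cong\ L^\infty(X_v)\mathbin{\bar\otimes}\big(D\subset M_{\kappa_vd}(LP_v)\big).
\]
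Here $D$ consists of the diagonal matrices whose entries lie in the algebras of $\kappa_vd$ boundary subgroups, which belong to distinct boundary components of $O_v$.
\end{lem}

\begin{proof}
Suppose that $\kappa_v=1$. Then $G_x$ is generated by a central element $h$ and by lifts of the generators in \eqref{pres}, subject to relations $x_j^{\alpha_j}=h^{\omega_j}$. Choose Borel functions $f_j$ on $\mathbb T$ with $f_j(z)^{\alpha_j}=z^{\omega_j}$. Send $h$ to $z\otimes1$, send $x_j$ to $f_j\otimes x_j$, and send each other generator $y$ to $1\otimes y$. Every group element goes to a function times its image in $P_v$. So this map preserves the trace, and it gives an isomorphism $LG_x\cong L^\infty(\mathbb T)\bar\otimes LP_v$. It takes each $L(G_\ep)$ to the tensor product of $L^\infty(\mathbb T)$ with the algebra of a boundary subgroup.

Suppose that $\kappa_v=2$. The centralizer $G^+$ of $H_x$ is the group of a Seifert manifold over $O_v$. Take $\gamma\in G_x\setminus G^+$, and let $q\in L(H_x)$ be the indicator function of the upper half circle. Then $\gamma q\gamma^{-1}=1-q$ and $qL(G_x)q=qL(G^+)$. Hence $LG_x\cong M_2(qLG^+)$, and $L(G_\ep)$ becomes the diagonal algebra $qL(G_\ep)\oplus qL(\gamma^{-1}G_\ep\gamma)$. These two groups belong to the two boundary tori that lie over $\ep$. Now apply the first case to $G^+$.
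\end{proof}

\subsection{The measured graph.}
Write $Z=L^\infty(X)$ and $B=L^\infty(E)$, where $X=\bigsqcup_vX_v$ and $E=\bigsqcup_\ep\widehat G_\ep$. The trace gives the measure $\nu$ on $E$ that restricts to Haar probability measure on each torus. The inclusion $Z\subset B$ defines a map $s:E\to X$. Conjugation by $J$ defines a measure-preserving involution $\iota$ of $E$. We put $r=s\circ\iota$.

Let $X_{[v]}=\bigsqcup_{v'\in[v]}X_{v'}$. Define a measure $\mu$ on $X$ by multiplying the measure of $X_{v'}$ by $\lambda(v',v)/\lambda_v$. Each $X_{[v]}$ then has mass one.

If $\ep$ leads from $v'$ to $w'$ and has multiplicity $m$, then $(s,r)$ maps $\widehat G_\ep$ onto $X_{v'}\times X_{w'}$ and is $m$-to-one almost everywhere. So $\widehat G_\ep$ splits into $m$ measurable sheets, each of density $1/m$ with respect to the product measure. Since $K(v',w')=\lambda(v',v)\lambda(w',w)K(v,w)$, we obtain the following description:
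\begin{equation}\label{sheets}
\parbox{0.8\textwidth}{over $X_{[v]}\times X_{[w]}$, the space $(E,\nu)$ is the disjoint union of copies of $(X_{[v]}\times X_{[w]},\,a\cdot\mu\otimes\mu)$, one for each $a\in\widehat K([v],[w])$.}
\end{equation}
Objects associated to $N'$ will carry a prime.

\begin{lem}\label{graph}
The following are equivalent.

\textup{(i)} $\widehat K_N=t\widehat K_{N'}$, up to a bijection between the classes.

\textup{(ii)} There are a nonsingular isomorphism $\phi:X\to X'$ and an isomorphism $\Phi:(E,\nu)\to(E',t\nu')$ with $s'\Phi=\phi s$ and $r'\Phi=\phi r$.

\textup{(iii)} There are such maps that also satisfy $\iota'\Phi=\Phi\iota$.
\end{lem}

\begin{proof}
Assume (i). Choose a measure-preserving $\phi:(X,\mu)\to(X',\mu')$ that induces the given bijection of classes. Choose a Borel linear order on $X$ and transport it to $X'$. By \eqref{sheets} we can define $\Phi$ on $\{s<r\}$ sheet by sheet. This set is a fundamental domain for $\iota$, because $\{s=r\}$ is null. Extending $\Phi$ equivariantly gives (iii).

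Clearly (iii) implies (ii). Assume (ii), and write $\phi^*\mu'=f\mu$. Let $[x]$ denote the class to which a point $x$ belongs. Comparing the masses of the atoms in the fibres of $(s,r)$ gives
\[
\widehat K_N([x],[y])=t\,f(x)f(y)\,\widehat K_{N'}([\phi x],[\phi y])\qquad\text{for almost all }(x,y).
\]
Take $x_1,x_2$ in one class, such that this holds for each of them and almost all $y$. Then
\[
f(x_1)\widehat K_{N'}([\phi x_1],\cdot)=f(x_2)\widehat K_{N'}([\phi x_2],\cdot).
\]
By construction, distinct rows of $\widehat K_{N'}$ are not proportional, and every row has a nonempty entry. Hence $[\phi x_1]=[\phi x_2]$ and $f(x_1)=f(x_2)$. The same argument applies to $\phi^{-1}$. So $\phi$ induces a bijection of classes, and $f$ is constant on each class. All classes have mass one, so $f=1$.
\end{proof}

\section{Boundary curves and free complements.}

In this section $P=P_v$ for a piece $v$ that is not small, and $\mathcal S$ is the generating set in \eqref{pres}. The assumption implies that $2(2g+b-1)+k\geq4$; this also holds for the orientation cover of any non-orientable hyperbolic base. Thus \emph{$P$ is a free product of two infinite groups}.

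A \emph{cocycle} is a map $\beta:P\to\ell^2(P)$ with $\beta(gh)=\beta(g)+g\beta(h)$. Call a vector $\xi\in\ell^2(P)$ \emph{tame} if it is real and $\sum_h(1+|h|)^2\xi(h)^2<\infty$, where $|\cdot|$ is word length. A cocycle is tame if its values on $\mathcal S$ are. We need the following result, which holds for every finitely generated group.

\begin{thm}[{\cite[Theorem 4.8, Corollaries 4.17 and 4.19]{GW}}]\label{flow}
Let $\beta$ be a tame cocycle, and let $C$ generate an infinite cyclic group. There is a trace-preserving automorphism $\theta$ of $L(P*\langle C\rangle)$ that fixes $C$ and satisfies
\[
\|\theta(g)-g\|\leq3\pi\|\beta(g)\|,\qquad\|\theta(g)-Cg\|\leq3\pi\|\beta(g)-\delta_1\|\qquad(g\in P).
\]
If $\beta(g)=(1-g)\xi$ for all $g$ in a subgroup, with $\xi\in\ell^2(P;\mathbb R)$, then $\theta$ is implemented on that subgroup by a unitary $V$ with $\|V-1\|\leq3\pi\|\xi\|$.
\end{thm}

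The next lemma is a form of the long-word computation in \cite{OAI,Sh2}.

\begin{lem}\label{words}
Let $u,v$ freely generate a free group. For $1\leq j\leq l$, put $p_j=u^{l}vu^{l^2}v\cdots vu^{l^j}$, and let $\Sigma_l=p_1+\dots+p_l$. Then $\tau(1_{[0,\Lambda]}(|\Sigma_l|))\to0$ as $l\to\infty$, for every $\Lambda$.
\end{lem}

\begin{proof}
The moment $\tau((\Sigma_l^*\Sigma_l)^a)$ counts the solutions of
\[
p_{i_1}^{-1}p_{j_1}\cdots p_{i_a}^{-1}p_{j_a}=1.
\]
For $l>a$, the exponent sum of $u$ shows that the $j$'s are a permutation of the $i$'s. Apart from $O(l^{a-1})$ tuples, the $i$'s differ pairwise by more than $2$. Equality of indices then defines a pairing of the $2a$ factors. If the pairing is non-crossing, the product is trivial.

Otherwise, cancel adjacent paired factors for as long as possible. What remains is a nonempty product of blocks $p_i^{-1}p_j$, in which consecutive indices differ by more than $2$. For $i<j$ the block is $vu^{l^{i+1}}\cdots vu^{l^j}$, and for $i>j$ it is the inverse of such a word. Each block contains at least three letters $v^{\pm1}$. The exponents $l^j$ are distinct, so a block loses at most one such letter at each end. The product is therefore nontrivial.

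It follows that the moments of $\Sigma_l^*\Sigma_l/l$ converge to the Catalan numbers. The limit law is the free Poisson law, which has no atom at $0$.
\end{proof}

\begin{lem}\label{cocycles}
\textup{(a)} There is a tame cocycle $\beta$ with $\beta(W)=\delta_1$ and $\beta(c_i)\in(1-c_i)\ell^2(P;\mathbb R)$ for $i<b$.

\textup{(b)} For every $\epsilon>0$ there are $w\in P$ and a tame cocycle $\beta$ such that $\|\beta(w)-\delta_1\|<\epsilon$ and $\|\beta(y)\|<\epsilon$ for $y\in\mathcal S$, and such that $\beta(c_i)=(1-c_i)\xi_i$ with $\xi_i$ real and $\|\xi_i\|<\epsilon$ for all $i\leq b$.
\end{lem}

\begin{proof}
For $\eta\in\mathcal H=\ell^2(P)^{\mathcal S}$, define a cocycle $\beta_\eta$ by
\[
\beta_\eta(y)=\eta_y\quad(y=y_j,y_j'),\qquad\beta_\eta(y)=(1-y)\eta_y\quad(y=x_j,c_i).
\]
Cocycles of finite groups are inner, and $(1-c_i)\ell^2(P)$ is dense. So the $\beta_\eta$ are pointwise dense in the space of all cocycles.

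The map $R:\eta\mapsto\beta_\eta(W)$ is given by a row over $\mathbb Z[P]$. The entry of $R$ at $y\in\mathcal S$ has the form $(1-\gamma_y)g_y$ with $\gamma_y,g_y\in P$. Explicitly, let $\pi$ be the part of $W$ that precedes the generator or commutator in question. Then $\pi^{-1}\gamma_y\pi$ equals $y$ for $y=x_j,c_i$. It equals $y_jy_j'y_j^{-1}$ for $y=y_j$, and $[y_j,y_j']y_j^{-1}$ for $y=y_j'$. The last two elements generate $\langle y_j,y_j'\rangle$. Induction along $W$ now shows that the $\gamma_y$ generate $P$. Since $P$ is not amenable, $RR^*=\sum_y(1-\gamma_y)(1-\gamma_y)^*$ is invertible.

If $A\in\mathbb R[P]$ is positive and invertible on $\ell^2(P)$, then $A^{-1}$ takes finitely supported real vectors to tame ones. Indeed, the $j$-th term of its Neumann series has exponentially small norm and enlarges supports by a distance $O(j)$. Taking $\eta=R^*(RR^*)^{-1}\delta_1$ proves (a).

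For (b), let $\mathcal K\subset\mathcal H\oplus\ell^2(P)$ be the kernel of the row $\widetilde R(\eta,\zeta)=R\eta-(1-W)\zeta$. For $(\eta,\zeta)\in\mathcal K$, the cocycle $\beta_\eta$ is inner on every $\langle c_i\rangle$, with implementing vector $\eta_{c_i}$ for $i<b$ and $\zeta$ for $i=b$. The projection onto $\mathcal K$ is $1-\widetilde R^*(\widetilde R\widetilde R^*)^{-1}\widetilde R$. Hence tame vectors are dense among the real vectors of $\mathcal K$. All the maps involved have real coefficients. It is therefore enough to find $w\in P$ and a small vector $(\eta,\zeta)\in\mathcal K$, possibly complex, such that $\beta_\eta(w)$ is close to $\delta_1$.

All our spaces are right $LP$-modules, and dimensions below are von Neumann dimensions. Let $q$ be the spectral projection of $W$ for a small arc around $1$. The submodule $\ker(qR)\subset\mathcal H$ has codimension at most $\tau(q)$, and it lies in the image of $\mathcal K$ under $(\eta,\zeta)\mapsto\eta$. So that image is dense.

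Choose elements $u,v$ of infinite order, one in each of two infinite groups whose free product is $P$. Cocycles that are inner on each of these groups realize all values in $(1-u)\ell^2\oplus(1-v)\ell^2$ on $(u,v)$. Consequently
\[
T:\mathcal K\to\ell^2(P)\oplus\ell^2(P),\qquad T(\eta,\zeta)=(\beta_\eta(u),\beta_\eta(v)),
\]
has dense range. Fix $\delta>0$. By polar decomposition there are a closed submodule $\mathcal L$ of codimension less than $\delta$ and a constant $\Lambda_0$, such that each $\xi\in\mathcal L$ has a preimage under $T$ of norm at most $\Lambda_0\|\xi\|$.

Fix $\Lambda>\Lambda_0/\delta$. By Lemma \ref{words}, choose $l$ with $\tau(1_{[0,\Lambda]}(|\Sigma_l|))<\delta$, and put $w=p_lv$. If $\beta(u)=0$, then $\beta(w)=\Sigma_l\beta(v)$. Let
\[
\mathcal L_1=\{\xi:(0,\xi)\in\mathcal L\}\cap1_{(\Lambda,\infty)}(|\Sigma_l|)\ell^2(P).
\]
Then $\Sigma_l\mathcal L_1$ is a closed submodule of dimension greater than $1-2\delta$. The projection of $\delta_1$ onto it is within $\sqrt{2\delta}$ of $\delta_1$, and equals $\Sigma_l\xi$ with $\xi\in\mathcal L_1$ and $\|\xi\|\leq1/\Lambda$. A preimage $(\eta,\zeta)$ of $(0,\xi)$ can be chosen of norm less than $\delta$, and it satisfies $\|\beta_\eta(w)-\delta_1\|<\sqrt{2\delta}$.
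\end{proof}

\begin{prop}\label{standard}
There is an isomorphism $LP\to L(\F_\infty)$ that takes $c_1,\dots,c_b$ to unitary conjugates of the first $b$ free generators.
\end{prop}

\begin{proof}
Let $M=L(P*\F_\infty)$, and let $C_1,C_2,\dots$ be the free generators of $\F_\infty$.

\emph{Step 1: there is an isomorphism $LP\to M$ that takes each $c_i$ to a unitary conjugate of itself.} Without cone points this is a case of \cite[Theorem 1.2]{GW}.

Call $\alpha\in\operatorname{Aut}(M)$ \emph{$\epsilon$-small} if $\|\alpha(y)-y\|_2<\epsilon$ for $y\in\mathcal S$, and if $\alpha(c_i)=V_ic_iV_i^*$ for $i\leq b$, with unitaries satisfying $\|V_i-1\|_2<\epsilon$. If $\alpha'$ is $\epsilon'$-small, then $\alpha\alpha'$ is $(\epsilon+\epsilon')$-small, with unitaries $\alpha(V_i')V_i$.

Fix $j$. Take $\beta$ and $w$ from Lemma \ref{cocycles}(b), and take $\theta$ from Theorem \ref{flow} with $C=C_j$. Let $\sigma$ be the automorphism that fixes $P$ and sends $C_j$ to $C_jw^{-1}$. Extend both by the identity on the other $C_i$. Then $\alpha_j=\sigma\theta$ is as small as we please, and $\alpha_j(w)$ is as close to $C_j$ as we please. We denote this word by $w_j$.

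Now choose $\alpha_1,\dots,\alpha_m$ successively, with the later ones so small that they hardly move the earlier words $w_j$. Since $\alpha_1\cdots\alpha_{j-1}$ fixes $C_j$, the product $\alpha=\alpha_1\cdots\alpha_m$ takes $w_j$ close to $C_j$ for all $j\leq m$. We conclude that, for any finite $F\subset M$ and $\epsilon>0$, there is an $\epsilon$-small $\alpha$ such that $F$ is within $\epsilon$ of $\alpha(\mathbb C[P])$ in $\|\cdot\|_2$.

Let $(z_i)$ be $\|\cdot\|_2$-dense in $M$, and let $\Theta_0=\mathrm{id}$. Applying the last statement to $\Theta_{m-1}^{-1}\{z_1,\dots,z_m\}$, construct $\Theta_m=\Theta_{m-1}\alpha^{(m)}$ and $a_{m,i}\in\mathbb C[P]$ with
\[
\|\Theta_m(a_{m,i})-z_i\|_2<2^{-m}\qquad(i\leq m).
\]
We take $\alpha^{(m)}$ to be $2^{-m}$-small, and so small that it moves each earlier $a_{m',i}$ by less than $2^{-m}$. Then $\Theta_m$ converges in $\|\cdot\|_2$ on $P$ to a trace-preserving representation, which extends to an embedding $\Theta:LP\to M$. Since $\|\Theta(a_{m,i})-z_i\|_2<2^{1-m}$, it is onto. The unitaries implementing $\Theta_m$ on $c_i$ form a Cauchy sequence in $\|\cdot\|_2$, and their limit implements $\Theta$ on $c_i$.

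\emph{Step 2.} Apply Theorem \ref{flow} to the cocycle of Lemma \ref{cocycles}(a), with $C=C_1$. Then $\theta(W)=C_1W$. Compose $\theta$ with the automorphism that fixes $P$ and sends $C_1$ to $C_1W^{-1}$. We get an automorphism of $M$ that takes $c_b$ to $C_1^{-1}$, and takes $c_i$ to a unitary conjugate of $c_i$ for $i<b$.

The elements $c_1,\dots,c_{b-1},C_1^{-1}$ freely generate a free factor of $P*\F_\infty$. A complementary free factor is the free product of $\F_\infty$ with finitely many finite cyclic groups, and its von Neumann algebra is $L(\F_\infty)$ by \cite{Dyk93}. Together with Step 1, this proves the proposition.
\end{proof}

\section{The algebra $\M$.}

\begin{thm}\label{model}
If $N$ has no small pieces, there is a trace-preserving isomorphism
\[
\M\cong\big(Z\mathbin{\bar\otimes}L(\F_\infty)\big)*_Z\W
\]
that is the identity on $\W=L^\infty(E)\rtimes_\iota\mathbb Z/2$.
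\end{thm}

\begin{proof}
Write $U=L(\F_\infty)$. Consider the inclusion $D\subset M_a(LP_v)$ of Lemma \ref{vertex}, where $a=\kappa_vd$. We claim that $D$ has a free complement isomorphic to $U$. By Proposition \ref{standard}, after conjugating by a diagonal unitary we may assume that
\[
LP_v=A_1*\dots*A_a*U,\qquad D=A_1\oplus\dots\oplus A_a .
\]

The algebras $D$ and $M_a(U)$ generate $M_a(LP_v)$, and they are free over the diagonal $\mathbb C^a$. Indeed, consider a matrix entry of an alternating product of elements centered over $\mathbb C^a$, at least one of which is in $D$. In it, centered elements of the $A_i$ are separated by elements of $U$. A separating element is centered whenever its two neighbours lie in the same $A_i$. Expanding the other elements of $U$ into scalar and centered parts gives reduced words, so the entry has trace zero.

Both $M_a(U)$ and $\mathbb C^a*U$ are isomorphic to $U$ \cite{Dyk93,Dyk94,Rad}. In a II$_1$ factor, any two partitions of unity into $a$ projections of equal trace are conjugate. So the inclusion $\mathbb C^a\subset M_a(U)$ is isomorphic to $\mathbb C^a\subset\mathbb C^a*U$, and
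\[
M_a(LP_v)=D*_{\mathbb C^a}(\mathbb C^a*U)=D*U .
\]
This proves the claim. Tensoring with $L^\infty(X_v)$ and summing over $v$ gives $\V=(Z\bar\otimes U)*_ZB$. By Lemma \ref{amalgam},
\[
\M=\big((Z\bar\otimes U)*_ZB\big)*_B\W=(Z\bar\otimes U)*_Z\W.\qedhere
\]
\end{proof}

\begin{cor}\label{suff}
If $N,N'$ have no small pieces and $\widehat K_N=t\widehat K_{N'}$, then $L(\pi_1N')\cong L(\pi_1N)^t$.
\end{cor}

\begin{proof}
Lemma \ref{graph}(iii) gives an isomorphism $\W\to\W'$ that takes $Z$ onto $Z'$ and preserves the normalized traces. By Theorem \ref{model}, $\M\cong\M'$. Comparing total masses gives $n=tn'$, and the conclusion follows.
\end{proof}

\section{Recovering the measured graph.}

From now on small pieces are allowed. Put $\Mt=\M\bar\otimes B(\ell^2)$ and $\Vt=\V\bar\otimes B(\ell^2)$. We identify $\M$ with a corner $e\Mt e$, and $Z$ with the centre of $\Vt$. For $z\in Z$, let $z^\flat=JzJ\in B$. Then $zJ=Jz^\flat$ and $z^\flat J=Jz$. Trace-preserving conditional expectations are denoted by $\mathbb E$.

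\begin{lem}\label{mixing}
\textup{(a)} Let $q\in Z$ be a projection, $A\subset Zq$ a diffuse unital subalgebra and $\psi:A\to Z$ a $*$-homomorphism. If $x\in q\Mt$ satisfies $ax=x\psi(a)$ for all $a\in A$, then $x\in\Vt$.

\textup{(b)} Let $\psi:Z\to\Vt$ be a $*$-homomorphism. If $\xi\in L^2(\Mt)\ominus L^2(\Vt)$ satisfies $z\xi=\xi\psi(z)$ for all $z\in Z$, then $\xi$ lies in the closed span of $\Vt J\Vt$.

\textup{(c)} The relative commutant of $Z^\flat$ in $\V$ is $B$.

\textup{(d)} Let $p\in B$ be a projection, and let $w_j$ be unitaries in $Bp$. Suppose that $\mathbb E_Z(w_jb)$ and $\mathbb E_{Z^\flat}(w_jb)$ tend to $0$ in $\|\cdot\|_2$ for all $b\in B$. Then every $x\in p\M p$ that commutes with all the $w_j$ lies in $\W$.
\end{lem}

\begin{proof}
If $H,G$ are subgroups of $\Gamma$ with $H\cap gGg^{-1}=1$, then $\ell^2(HgG)$ is the coarse $LH$--$LG$ bimodule. In a sum of coarse bimodules, $\langle a_j\xi b_j,\xi\rangle\to0$ whenever $(a_j)$ and $(b_j)$ are bounded and $a_j\to0$ weakly. So such a sum contains no nonzero vector that intertwines a diffuse algebra on the left into the algebra on the right.

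By Lemma \ref{tree}(a), this applies to the $Z$--$Z$ bimodule spanned by the moves with $s(g\ep')\neq s(\ep)$. It also applies to the $Z$--$\V$ bimodule spanned by the moves with $d(s(\ep),s(g\ep'))\geq2$. By Lemma \ref{tree}(b), it applies to the $Z^\flat$--$B$ bimodule $L^2(\V)\ominus L^2(B)$. These three statements give (a), (b) and (c) respectively. For (a), first multiply $x$ on the right by a finite projection of $\Vt$. For (b), use Lemma \ref{amalgam}.

We turn to (d). In the summand $L(G_\ep)$ of $B$, the algebras $L(H_{s(\ep)})$ and $L(H_{r(\ep)})$ have bases of at most two elements over $Z$ and over $Z^\flat$ respectively. So the part of the Fourier series of $w_j$ carried by any coset of $H_{s(\ep)}$ or $H_{r(\ep)}$ tends to $0$ in $\ell^2$. Let $x=[\ep,g,\ep']$ be a move orthogonal to $\W$, and let $y$ be any move. Then $\mathbb E_B(x^*w_jy)$ involves only the Fourier coefficients of $w_j$ on one coset of $G_\ep\cap G_{g\ep'}$. By Lemma \ref{tree}(c), it tends to $0$. By density, $\|\mathbb E_B(x^*w_jy)\|_2\to0$ for all $x\in\M\ominus\W$ and $y\in\M$.

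If $x\in p\M p$ commutes with the $w_j$, then so does $x_0=x-\mathbb E_\W(x)$. Thus $\|\mathbb E_B(x_0^*x_0)\|_2=\|\mathbb E_B(x_0^*w_jx_0)\|_2\to0$, and $x_0=0$.
\end{proof}

We recall Popa's intertwining criterion \cite[Theorem 2.1]{Pop}. Let $A\subset fMf$ and $Q\subset M$ be tracial von Neumann algebras. We write $A\prec_MQ$ if there are projections $f_0\in A$ and $p\in Q$, a unital normal $*$-homomorphism $\psi:f_0Af_0\to pQp$ and a nonzero partial isometry $v\in f_0Mp$ such that $av=v\psi(a)$ for all $a\in f_0Af_0$. This fails if and only if there are unitaries $w_j\in A$ with $\|\mathbb E_Q(xw_jy)\|_2\to0$ for all $x,y\in M$.

We shall use two theorems on normalizers. In both, $A\subset fMf$ is abelian, $\mathcal N$ is the von Neumann algebra generated by its normalizer in $fMf$, and $M_0$ is amenable.
\begin{itemize}
\item[(V)] If $M=M_1*_{M_0}M_2$, then $A\prec M_0$, or $\mathcal N\prec M_i$ for some $i$, or $\mathcal N$ is amenable \cite[Theorem A]{Vae}.
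\item[(PV)] If $M=M_0\bar\otimes LP$ with $P$ a non-elementary hyperbolic group, then $A\prec M_0$ or $\mathcal N$ is amenable \cite[Theorem 1.4]{PV}.
\end{itemize}

Assume now that $L(\pi_1N')\cong L(\pi_1N)^t$. We may then identify $\Mt$ with $\Mt'$ in such a way that $\Tr=t\Tr'$.

\begin{lem}\label{local}
For every nonzero projection $q\in Z$ there is a nonzero partial isometry $v\in\Mt$ with $vv^*\in\Vt q$, $v^*v\in\Vt'$ and $v^*\Vt v=v^*v\Vt'v^*v$.
\end{lem}

\begin{proof}
Choose a nonzero projection $f\in\V q$ with $\Tr(f)\leq\Tr(e')$. After a unitary conjugation we may assume that $f\leq e'$. The algebra $A=Zf$ commutes with $Q=f\V f$, which has no amenable direct summand by Lemma \ref{vertex}.

We claim that $A\prec_{\M'}Z'$. If not, there are unitaries $w_j\in A$ with $\mathbb E_{Z'}(xw_jy)\to0$ for all $x,y\in\M'$. The same then holds for the expectation onto $J'Z'J'$. Apply (V) to $\M'=\V'*_{B'}\W'$. Since $B'$ and $\W'$ are amenable, we get $A\prec B'$ or $Q\prec\V'$.

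Let $\mathcal C=B'$ in the first case and $\mathcal C=\V'$ in the second, and take corresponding $f_0,p,\psi,v$. The element $y=\mathbb E_{\mathcal C}(v^*v)$ commutes with the range of $\psi$. Replacing $p$ by a spectral projection of $y$, we may assume that $y$ is invertible in $p\mathcal Cp$. The unitaries $w_j'=\psi(w_jf_0)$ satisfy $w_j'=\mathbb E_{\mathcal C}(v^*w_jv)y^{-1}$. Hence
\begin{equation}\label{transfer}
\mathbb E_{Z'}(aw_j'b)\to0,\qquad\mathbb E_{J'Z'J'}(aw_j'b)\to0\qquad(a,b\in\mathcal C).
\end{equation}

In the first case, $vv^*\in f_0Qf_0$ by Lemma \ref{mixing}(a). The non-amenable algebra $v^*Qv$ commutes with all the $w_j'$. By \eqref{transfer} and Lemma \ref{mixing}(d), it lies in $\W'$, which is impossible.

In the second case, $\psi(Af_0)$ commutes with $\psi(f_0Qf_0)\subset\V'$, which has no amenable direct summand. By Lemma \ref{vertex}, each summand of $\V'$ is the tensor product of a matrix algebra over its centre with the algebra of a non-elementary hyperbolic group. So (PV) gives $\psi(Af_0)\prec_{\V'}Z'$, which contradicts \eqref{transfer}. The claim follows.

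Now take $f_0,\psi,v$ that witness $A\prec Z'$. The algebras $Af_0$ and $\psi(Af_0)$ are diffuse. By Lemma \ref{mixing}(a), their relative commutants are corners of $\Vt$ and of $\Vt'$. Thus $vv^*\in\Vt q$ and $v^*v\in\Vt'$. Both $v^*\Vt v$ and $v^*v\Vt'v^*v$ equal the relative commutant of $v^*Av=\psi(Af_0)v^*v$ in $v^*v\Mt v^*v$.
\end{proof}

\begin{lem}\label{global}
There is a unitary $u\in\Mt$ with $u^*\Vt u=\Vt'$.
\end{lem}

\begin{proof}
Let $v$ be as in Lemma \ref{local}, and let $z\in Z$ and $z'\in Z'$ be the central supports of $vv^*$ and $v^*v$. Choose partial isometries $a_j\in\Vt$, $j\in\mathbb N$, with $a_j^*a_j=vv^*$ and $\sum a_ja_j^*=z$. Choose $a_j'\in\Vt'$ in the same way for $v^*v$ and $z'$. Then $\sum a_jva_j'^*$ is a partial isometry that conjugates $\Vt z$ onto $\Vt'z'$.

Take a maximal family $(u_i)$ of partial isometries of this kind, with orthogonal range projections $z_i$. By Lemma \ref{local}, $\sum z_i=1$. For $i\neq j$, the element $u_iu_j^*$ intertwines corners of $Z$, so it lies in $\Vt$ by Lemma \ref{mixing}(a). It also lies in $z_i\Mt z_j$, so it is zero. Thus the source projections $z_i'$ are orthogonal.

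Suppose that $\sum z_i'\neq1$. Exchanging the roles of $N$ and $N'$, we find a nonzero partial isometry $u_0$ of the same kind whose source is orthogonal to all the $z_i'$. Then $u_0^*u_i\neq0$ for some $i$, and this contradicts Lemma \ref{mixing}(a) for $N'$ in the same way. So $u=\sum u_i$ is the required unitary.
\end{proof}

\begin{prop}\label{edges}
Condition \textup{(ii)} of Lemma \ref{graph} holds.
\end{prop}

\begin{proof}
By Lemma \ref{global} we may assume that $\Vt=\Vt'$, and hence that $Z=Z'$. For $z\in Z$, put $z^\sharp=J'zJ'\in B'$. Call a partial isometry $w\in e\Vt e'$ \emph{matching} if $z^\flat w=wz^\sharp$ for all $z\in Z$. By Lemma \ref{mixing}(c), a matching $w$ satisfies $ww^*\in B$, $w^*w\in B'$ and $w^*Bw=B'w^*w$.

Let $q\in B$ be a nonzero projection. The vector $qJ$ is orthogonal to $L^2(\Vt)$, and $z\,qJ=qJ\,z^\flat$ for $z\in Z$. By Lemma \ref{mixing}(b) for $N'$, it lies in the closed span of $\Vt J'\Vt$. So there is $a\in\Vt$ with
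\[
y=\mathbb E_{\Vt}(qJaJ')\neq0 .
\]
Since $Z$ is central in $\Vt$, we have $z^\flat qJaJ'=qJazJ'=qJaJ'z^\sharp$. Hence $z^\flat y=yz^\sharp$, and the polar part of $y$ is a nonzero matching partial isometry with range under $q$. By symmetry, there is one with source under any nonzero projection of $B'$.

Take a maximal family $(w_i)$ of matching partial isometries with orthogonal ranges. These ranges add up to $e$. For $i\neq j$, the element $w_iw_j^*$ commutes with $Z^\flat$, so it lies in the abelian algebra $B$. Its left and right supports are orthogonal, so it is zero. Thus the sources of the $w_i$ are orthogonal.

The sources add up to $e'$. Otherwise there would be a nonzero matching $w_0$ with source orthogonal to all of them. Some $w_0^*w_i$ would then be a nonzero element of $B'$ with orthogonal left and right supports.

Let $w=\sum w_i$. Then $b\mapsto w^*bw$ is an isomorphism $B\to B'$ that preserves $\Tr=t\Tr'$. It takes $ze$ to $ze'$ and $z^\flat$ to $z^\sharp$. The maps $\Phi$ and $\phi$ induced by this isomorphism and by the identification $Z=Z'$ are as required.
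\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{edges} and Lemma \ref{graph} show that (a) implies (b). The converse, in the absence of small pieces, is Corollary \ref{suff}.
\end{proof}

\subsection{Some examples.}

\subsubsection{Two pieces and one torus.}
Here $\widehat K$ has two classes, joined by $m$ edges of weight $1/m$. Among such manifolds without small pieces, the multiplicity $m$ is therefore a complete invariant, both for isomorphism and for stable isomorphism. Every $m\geq1$ occurs for a closed manifold. We denote by $M_\circ$ the factor obtained for $m=1$.

\subsubsection{Non-positive curvature.}
Take two copies of the product of a one-holed torus with a circle. Let $c_1,c_2$ be the boundary curves and $h_1,h_2$ the fibres. For $k\in\mathbb Z$, let $N_k$ be the closed manifold obtained by the gluing $c_2=h_1$, $h_2=c_1h_1^k$. Then $m=1$, so $L(\pi_1N_k)\cong M_\circ$ for all $k$.

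Product metrics on the two pieces make $N_0$ locally CAT(0). For $k\neq0$, the group $\pi_1N_k$ is not CAT(0), by a well-known argument (cf.\ \cite{Lee}). In a geometric action, the group of the JSJ torus would act on a flat by translations. Translation in the direction of $h_i$ is a homomorphism on the centralizer of $h_i$ \cite[II.6]{BH}, and it vanishes on the commutator $c_i$. So $c_i\perp h_i$, which gives $0=\langle c_2,h_2\rangle=k\|h_1\|^2$, a contradiction.

\subsubsection{A right-angled Artin group.}
The group $\langle a,b,c,d\mid[a,b],[b,c],[c,d]\rangle$ is the fundamental group of a graph manifold with boundary. It is made of two copies of a pair of pants times a circle, glued along one torus with $m=1$. This group has cohomological dimension two, and its factor $M_\circ$ is also that of the closed aspherical $3$-manifolds $N_k$.

\subsubsection{Complete bipartite graphs.}
Suppose that $N$ has no small pieces, that its JSJ graph is the complete bipartite graph on $a+b$ vertices, and that all multiplicities are $1$. The vertices on each side are twins, and $\widehat K_N$ has a single edge, of weight $ab$. Hence $L(\pi_1N)\cong M_\circ^{1/ab}$. Two such factors are isomorphic exactly when the products $ab$ agree.

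\end{document}
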